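\documentclass[11pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\def\Cc{{\mathcal C}_c^+}
\def\dist{\mathrm{dist}}
\def\eps{\varepsilon}
\def\HH{{\mathbb H}}
\def\I{{\mathcal I}}
\def\J{{\mathcal J}}
\def\Per{\mathrm{Per}}
\def\RR{{\mathbb R}}
\def\SS{{\mathbb S}}
\def\Sym{\mathrm{Sym}}
\def\XX{{\mathbb X}}

\begin{document}

\title{Limits of iterated symmetrizations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every sequence of polarizations and Steiner symmetrizations converges in shape: after correction by orthogonal maps that depend only on the sequence, the iterated rearrangements of every compact set and of every nonnegative $L_p$-function converge. For Steiner symmetrization we also identify the limits. Each sequence of directions singles out a reflection group, and the limits are dense among the functions that are Steiner symmetric about all its mirrors. This gives a necessary and sufficient condition on the directions for a sequence and all its tails to round every set to a ball. Whenever the condition holds, the perimeter converges as well, for every bounded measurable initial set. The condition is satisfied by all sequences of discrepancy $O(N^{-1/2})$, and almost surely by non-degenerate random sequences that are stationary, or pairwise independent and identically distributed. These results settle two problems of Bianchi, Burchard, Gronchi, and Vol\v{c}i\v{c}.
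\end{abstract}
\maketitle

\section{Introduction}

Steiner's approach to the isoperimetric inequality is to symmetrize a set repeatedly, lowering its perimeter at every step, until it becomes a ball in the limit. The same scheme, with Steiner symmetrization or with polarization as the basic step, underlies many sharp inequalities in geometry and analysis. It works when the steps are carefully chosen, and also when they are chosen independently at random~\cite{Mani,Schaft1,Volcic,BF}. Other sequences behave differently. Even if the directions are dense in the sphere, the symmetrals may turn forever without becoming round~\cite{BKLYZ,BF}.

This paper is about arbitrary sequences, acting on arbitrary sets and functions. We ask three questions. Can the shape of the symmetrals oscillate, or only their position? Which sequences lead to the ball, and where do the others lead? And if the symmetrals approach the ball, does the perimeter decrease all the way to that of the ball, or can an excess survive in fine wrinkles?

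We show that the shape always converges. For Steiner symmetrization, there is just one obstruction to becoming round: the directions eventually belong to the roots of a proper reflection group, which is allowed to drift slowly in a precise sense. If this obstruction is absent, then no excess perimeter survives. None of these statements needs convexity or regularity of the initial set.

\section{Main results}

Let $d\ge 2$, and let $\XX$ be one of the spaces $\SS^d$, $\RR^d$, $\HH^d$, with volume $m$ and origin $o$. We write $B_L$ for the closed ball of radius $L$ about $o$, and $K_\delta=\{x:\dist(x,K)\le\delta\}$ for the parallel sets of a compact set $K$. The isometries fixing $o$ form the group $O(d)$, which acts on functions by $Rf=f\circ R^{-1}$. The nonnegative continuous functions of compact support are denoted by $\Cc$, and the nonnegative $p$-integrable functions by $L_p^+$. As usual, $A^*$ is the centered ball with the volume of $A$, and $f^*$ is the symmetric decreasing rearrangement of $f$.

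Let $H\subset\XX$ be a closed half-space containing $o$, and let $\sigma$ be the reflection at its boundary. The {\bf polarization} of $f$ equals $\max\{f,f\circ\sigma\}$ on $H$ and $\min\{f,f\circ\sigma\}$ elsewhere. Sets are polarized through their indicator functions.

For a unit vector $u\in\RR^d$, let $\sigma_u$ be the reflection at $u^\perp$, and let $\Pi_u$ be the orthogonal projection onto $u^\perp$. The {\bf Steiner symmetrization} $S_uf$ is obtained by rearranging $f$ symmetrically and decreasingly about $u^\perp$ on each line parallel to $u$. For a compact set $K$, each non-empty intersection with such a line is replaced by the closed segment of equal measure centered on $u^\perp$, so that $S_uK$ is compact.

Both rearrangements preserve order and distribution functions, fix the balls $B_L$, map $\Cc$ into itself, and increase neither $L_p$-distances ($1\le p\le\infty$) nor Lipschitz constants. On compact sets they satisfy
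\begin{equation}\label{eq:smoothing}
(SK)_\delta\subset S(K_\delta)\,,
\end{equation}
see~\cite{BS,BBGV}. Given a sequence $\{S_n\}_{n\ge1}$ of rearrangements, we put
$$
T_{k,n}=S_n\circ\dots\circ S_{k+1}\,,\qquad T_n=T_{0,n}\,,
$$
and let $T_{k,n}$ be the identity for $n\le k$.

\begin{thm}[Convergence in shape]\label{thm:shape}
Let $\{S_n\}$ be any sequence of polarizations on $\XX=\SS^d$, $\RR^d$, or $\HH^d$. On $\RR^d$, some or all of the $S_n$ may instead be Steiner symmetrizations. There exist $R_n\in O(d)$ such that, for every $k\ge0$, as $n\to\infty$,
\begin{itemize}
\item[(a)] $R_nT_{k,n}f$ converges uniformly for every $f\in\Cc$, and in $L_p$ for every $f\in L_p^+$, $1\le p<\infty$;
\item[(b)] $R_nT_{k,n}K$ converges to a compact set, in Hausdorff distance and in symmetric difference, for every non-empty compact $K\subset\XX$.
\end{itemize}
\end{thm}

If $S_n=S_{u_n}$ for all $n$, then $R_n$ may be replaced with $R_n\sigma_{u_n}$, and so the $R_n$ can be taken to be rotations. The theorem thus gives an affirmative answer to Problem~6.2 of Bianchi, Burchard, Gronchi, and Vol\v{c}i\v{c}~\cite{BBGV}. The case of convex bodies was recently solved by Ulivelli~\cite{Ulivelli}.

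The remaining results concern Steiner symmetrizations $S_n=S_{u_n}$ on $\RR^d$. A {\bf root set} is a non-empty closed set $\Phi\subset\SS^{d-1}$ with $\sigma_v\Phi=\Phi$ for all $v\in\Phi$. It is {\bf proper} if $\Phi\ne\SS^{d-1}$. Let $G_\Phi$ be the closed group generated by the $\sigma_v$ with $v\in\Phi$, and put
$$
\Sym(\Phi)=\{g\in\Cc: S_vg=g\ \text{for all}\ v\in\Phi\}\,.
$$
Every root set is an orthogonal union of a finite root system, normalized to unit length, and of the unit spheres of some subspaces (Lemma~\ref{lem:roots}).

A sequence $\{R_n\}$ in $O(d)$ is a {\bf slow frame} for $\{u_n\}$ if its increments $Q_n=R_{n-1}^{-1}R_n$ satisfy, in operator norm,
\begin{equation}\label{eq:slow}
\sum_{n}\Bigl(\|Q_n-I\|^2+\|\Pi_{u_n}(Q_n-I)\Pi_{u_n}\|\Bigr)<\infty\,.
\end{equation}
Such a frame may tilt the current direction $u_n$ by square-summable angles, but it may spin about that direction only by summable angles. A root set $\Phi$ {\bf captures} $\{u_n\}$ if there is a slow frame with $R_nu_n\in\Phi$ for all large $n$.

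\begin{thm}[Description of the limits]\label{thm:type}
Every sequence of directions $\{u_n\}$ is captured by a root set $\Phi$, with a slow frame $\{R_n\}$, such that
\begin{itemize}
\item[(a)] the conclusions of Theorem~\ref{thm:shape} hold with these $R_n$;
\item[(b)] the functions $\lim_n R_nT_{k,n}f$ with $k\ge0$ and $f\in\Cc$ form a uniformly dense subset of $\Sym(\Phi)$;
\item[(c)] every root set that captures $\{u_n\}$ contains a congruent copy of $\Phi$.
\end{itemize}
\end{thm}

An isometry of a compact metric space into itself is onto, so (c) determines $\Phi$ up to congruence. We call $\Phi$ the {\bf type} of the sequence. Every root set occurs as a type (Section~\ref{sec:examples}).

A sequence of directions is {\bf universal} if $T_{k,n}f\to f^*$ uniformly for all $f\in\Cc$ and all $k\ge0$. As in~\cite{CD,BGG}, this definition requires convergence from every starting index.

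\begin{cor}[Criteria for convergence]\label{cor:criterion}
Let $\{u_n\}$, $\Phi$, and $\{R_n\}$ be as in Theorem~\ref{thm:type}.
\begin{itemize}
\item[(a)] The sequence is universal if and only if no proper root set captures it. It suffices to test the finite irreducible root systems of rank $d$ and the sets $(V\cup V^\perp)\cap\SS^{d-1}$, where $V$ is a subspace with $0<\dim V<d$.
\item[(b)] The uncorrected sequences $T_{k,n}f$ converge uniformly for all $k\ge 0$ and $f\in\Cc$ if and only if the cosets $G_\Phi R_n$ converge.
\end{itemize}
\end{cor}

For $d\ge3$, the list in (a) is finite up to congruence. In the plane, the criterion says that $u_n=(\cos\beta_n,\sin\beta_n)$ is universal if and only if
\begin{equation}\label{eq:plane}
\sum_n\sin^2\bigl(q(\beta_n-\beta_{n-1})\bigr)=\infty\qquad\text{for every integer}\ q\ge1\,.
\end{equation}

The third theorem shows that universal sequences automatically converge in a stronger sense. Here $\Per$ is the perimeter in the sense of Caccioppoli and De Giorgi. It need not be finite for the initial set.

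\begin{thm}[Convergence of the perimeter]\label{thm:per}
If $\{u_n\}$ is universal, then
$$
\lim_{n\to\infty}\Per(T_nA)=\Per(A^*)
$$
for every bounded measurable set $A\subset\RR^d$. Likewise, the total variation of $T_nf$ converges to that of $f^*$ for every bounded measurable $f\ge0$ of bounded support.
\end{thm}

In other words, Steiner's process yields a minimizing sequence for the isoperimetric problem from every bounded starting set.

The criterion is easy to apply. The {\bf discrepancy} $D(N)$ of $\{u_n\}$ is the supremum, over all spherical caps, of the absolute difference between the normalized area of the cap and the fraction of $u_1,\dots,u_N$ that it contains. A set of directions is {\bf generating} if its reflections generate a dense subgroup of $O(d)$, or equivalently, if it lies in no proper root set.

\begin{cor}\label{cor:examples}
Let $d\ge2$.
\begin{itemize}
\item[(a)] {\rm (Low discrepancy).} Every sequence in $\SS^{d-1}$ with $D(N)=O(N^{-1/2})$ is universal.
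\item[(b)] {\rm (Dependent directions).} A random sequence $\{U_n\}$ is almost surely universal if the $U_n$ are pairwise independent and have a common distribution whose support is generating. The same holds if $\{U_n\}$ is stationary and the set $\{U_1,U_2,\dots\}$ is almost surely generating.
\end{itemize}
\end{cor}

Part (a) solves Problem~5.2 of~\cite{BBGV}, which asks about planar sequences with $D(N)=O(N^{-1}\log N)$. In the plane, the exponent $1/2$ cannot be lowered. Part (b) answers, for Steiner symmetrization, the question of Burchard and Fortier~\cite[Section 3]{BF} whether independence can be weakened.

\section{Related work and outline of the proofs}

Almost sure convergence of random Steiner symmetrizations was proved by Mani-Levitska for convex bodies~\cite{Mani}, and by Van Schaftingen~\cite{Schaft1} and Vol\v{c}i\v{c}~\cite{Volcic} for general sets and functions. Burchard and Fortier~\cite{BF} treated independent polarizations and Steiner symmetrizations with very non-uniform distributions. Their question about conditions for the convergence of non-random sequences is the starting point of this paper. For other random processes, see~\cite{DVS,KS}.

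Two ways of missing the ball have been studied. If only finitely many directions are used, then the symmetrals converge to a set that is symmetric under the recurring reflections. This is due to Klain for convex bodies~\cite{Klain}, and was extended to compact sets in~\cite{BBGV}. If the angles between successive directions are square-summable, then the symmetrals may diverge~\cite{BKLYZ,BF}, but they converge in shape~\cite{BBGV}. The first case corresponds to a constant frame, and the second to a root set with two elements. Theorem~\ref{thm:type} says that every sequence is described by a combination of the two mechanisms.

On convex bodies, Steiner symmetrization can be compared with Minkowski symmetrization, which acts linearly on support functions. Klartag used this comparison to bound the rate of convergence~\cite{Klartag}. Coupier and Davydov used it to show that the two operations have the same universal sequences~\cite{CD}; with Fourier series, their result offers another route to Eq.~\eqref{eq:plane}. Bianchi, Gardner, and Gronchi proved that sequences which are universal for convex bodies are universal for compact sets~\cite{BGG}.

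The closest work is that of Ulivelli~\cite{Ulivelli}. He deduces from the same comparison that the Steiner symmetrals of convex bodies always converge in shape, with correcting rotations that are independent of the body and have square-summable increments. The comparison controls only the convex hull of a general set, and it does not apply to polarization. Moreover, square-summability alone cannot characterize universal sequences: Corollary~\ref{cor:criterion} becomes false if the second term in Eq.~\eqref{eq:slow} is dropped (Section~\ref{sec:examples}). We do use several steps of his argument, namely averaging over an orbit, reducing to finite dimensions by the descending chain condition, and lifting the nearest point projection onto the orbit to the group.

For convex bodies, Theorem~\ref{thm:per} follows from the continuity of surface area. On general sets the perimeter is only lower semicontinuous. Burchard and Chambers showed that it becomes finite after $d$ symmetrizations in independent directions~\cite{BC}. We know of no earlier identification of its limit for general sets, even for independent uniform directions.

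The proof of Theorem~\ref{thm:shape} uses many monotone functionals at once. The multiple integrals of Rogers and Brascamp, Lieb, and Luttinger~\cite{Rogers,BLL} increase along the sequence, and therefore take equal values on any two accumulation points. We observe that there are enough of these integrals to determine a function up to an orthogonal map. This step is in the spirit of Gromov's reconstruction of a metric measure space from the distances between random points~\cite{Gromov}.

The other two theorems rest on the fact that Steiner symmetrization is asymptotically linear, without any convexity. Tested against a smooth function, it differs from the projection
$$
P_u=\tfrac12(I+\sigma_u)
$$
by at most a multiple of the drop in the moment of inertia. These errors are summable along every sequence. We show that a sequence of projections with summable errors produces a slow frame, and conversely, that symmetric functions survive along a slow frame. The surface area measures of the symmetrals obey the same linear recursion, with errors bounded by the drop in perimeter. Along a universal sequence they must become isotropic. The limiting perimeter can then be read off from the shadow of the set in the last direction of symmetrization.

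\section{Convergence in shape}

For $p\ge1$ and numbers $a_{ij}\ge0$, consider the kernel
\begin{equation}\label{eq:kernel}
\Psi(x_1,\dots,x_p)=\prod_{0\le i<j\le p}e^{-a_{ij}\dist(x_i,x_j)}\,,\qquad x_0=o\,,
\end{equation}
and the functional
$$
\J_\Psi(f_1,\dots,f_p)=\int_{\XX^p}\Psi(x_1,\dots,x_p)\prod_{i=1}^pf_i(x_i)\,dm(x_1)\dots dm(x_p)\,.
$$
The first lemma is known; for polarization, see~\cite{BSch,Mor}.

\begin{lem}[Monotonicity]\label{lem:mono}
If $S$ is a polarization or a Steiner symmetrization, then $\J_\Psi(Sf_1,\dots,Sf_p)\ge\J_\Psi(f_1,\dots,f_p)$ for all $f_1,\dots,f_p\in\Cc$.
\end{lem}

\begin{proof}
For $S=S_u$, write $x_i=y_i+t_iu$ and fix $y_1,\dots,y_p\perp u$. Each factor of $\Psi$ is a symmetric decreasing function of some $t_j$ or $t_i-t_j$. By~\cite{Rogers,BLL}, the integral over $\RR^p$ of a product of nonnegative functions of linear forms does not decrease when all these functions are replaced by their symmetric decreasing rearrangements. Now integrate over the $y_i$.

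For a polarization, fix $x_1,\dots,x_p\in H$, and sum the integrand over the $2^p$ configurations in which each $x_i$ is either kept ($s_i=1$) or reflected ($s_i=-1$). Put $s_0=1$. Each factor of $\Psi$ has the form $b_{ij}+c_{ij}s_is_j$ with $b_{ij},c_{ij}\ge0$. The value of $f_i$ has the form $\alpha_i+\beta_is_i$ with $\alpha_i\ge0$. Every monomial in the signs sums to $0$ or $2^p$, so the sum is a polynomial in $\beta_1,\dots,\beta_p$ with nonnegative coefficients. Polarization replaces each $\beta_i$ by $|\beta_i|$, which cannot decrease the sum. Now integrate over $H^p$.
\end{proof}

\begin{lem}[Reconstruction]\label{lem:reconstruct}
Let $\{g_j\}$ and $\{h_j\}$ be sequences in $\Cc$ such that
\begin{equation}\label{eq:same}
\J_\Psi(g_{j_1},\dots,g_{j_p})=\J_\Psi(h_{j_1},\dots,h_{j_p})
\end{equation}
for all $p$, all kernels in Eq.~\eqref{eq:kernel}, and all indices $j_1,\dots,j_p$, repetitions allowed. Then there is one $R\in O(d)$ with $h_j=Rg_j$ for all $j$.
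\end{lem}

\begin{proof}
For fixed $p$, the kernels are closed under multiplication and include the constant $1$. They separate the orbits of $O(d)$ on $\XX^p$, because a finite configuration in $\XX$ is determined up to isometry by its mutual distances. By the Stone-Weierstrass theorem on $(B_L)^p/O(d)$, with $L$ large, Eq.~\eqref{eq:same} holds for every continuous $O(d)$-invariant kernel.

Take $\Psi=\int_{O(d)}\prod_i\phi_i(Rx_i)\,dR$, where the $\phi_i$ are continuous and $dR$ is the Haar probability measure. With $\langle g,\phi\rangle=\int g\phi\,dm$, this gives
$$
\int_{O(d)}\prod_{i=1}^p\langle Rg_{j_i},\phi_i\rangle\,dR=\int_{O(d)}\prod_{i=1}^p\langle Rh_{j_i},\phi_i\rangle\,dR\,.
$$
Let $\{\psi_l\}$ be a sequence that is dense in the continuous functions on $\XX$ for locally uniform convergence. For each $N$, the bounded random vectors $(\langle Rg_j,\psi_l\rangle)_{j,l\le N}$ and $(\langle Rh_j,\psi_l\rangle)_{j,l\le N}$ have the same moments, and hence the same distribution. The support of this distribution is the range of either vector as $R$ runs over $O(d)$. Therefore the compact set
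$$
\{R\in O(d):\langle Rg_j,\psi_l\rangle=\langle h_j,\psi_l\rangle\ \text{for all}\ j,l\le N\}
$$
is non-empty. These sets decrease with $N$, and any $R$ in their intersection has the required property.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Choose a countable, uniformly dense family of Lipschitz functions in $\Cc$, and let $\{(k_j,f_j)\}_{j\ge1}$ list all pairs consisting of an integer $k\ge0$ and a member of the family. Put
$$
y_n=(T_{k_j,n}f_j)_{j\ge1}\,.
$$
For each $j$, the supports, suprema, and Lipschitz constants of the $j$-th entries are bounded in $n$. By the Arzel\`a-Ascoli theorem, the $y_n$ lie in a compact metrizable product space on which $O(d)$ acts continuously.

By Lemma~\ref{lem:mono}, the value of $\J_\Psi$ on any given entries of $y_n$ is eventually nondecreasing in $n$. It is bounded, and hence converges. By Lemma~\ref{lem:reconstruct}, all accumulation points of $\{y_n\}$ lie in a single orbit $O(d)y$. Choose $R_n$ to minimize the distance from $R_ny_n$ to $y$. This minimum tends to zero along every convergent subsequence of $\{y_n\}$, and so $R_ny_n\to y$. Since the maps $R_nT_{k,n}$ do not increase uniform distances, $R_nT_{k,n}f$ is uniformly Cauchy for all $f\in\Cc$ and $k\ge0$. The rest of the proof uses only this property of the $R_n$.

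For $f\in\Cc$ the supports stay bounded, so convergence also holds in $L_p$. By density and contraction, it extends to $L_p^+$. This proves (a).

For (b), we pass to parallel sets, as in~\cite{BBGV}. Let $K_n=T_{k,n}K$ and $M_n=R_nK_n$, and fix $\delta>0$. By Eq.~\eqref{eq:smoothing},
$$
(M_n)_\delta\subset R_nT_{l,n}\bigl((K_l)_\delta\bigr)\qquad(n\ge l\ge k)\,.
$$
Thus $a_n=m((K_n)_\delta)$ decreases to a limit $a$, and the two sides of this inclusion differ by a set of volume $a_l-a_n\le a_l-a$. For fixed $l$, the right hand side converges in symmetric difference by (a). Taking $l$ large, we see that $(M_n)_\delta$ is Cauchy in symmetric difference.

Let $M$ and $M'$ be accumulation points of $\{M_n\}$ in Hausdorff distance. Suppose that $\dist(x,M')>2\delta>0$ for some $x\in M$. Then the ball of radius $\delta/2$ about $x$ is contained in $(M_n)_\delta$ for infinitely many $n$, and disjoint from it for infinitely many $n$. This contradicts the Cauchy property. Hence $M\subset M'$, and by symmetry $M=M'$. By compactness, $M_n\to M$ in Hausdorff distance.

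Finally, for every $\delta>0$ and all large $n$ we have $M_n\subset M_\delta$ and $m(M)\le m((M_n)_\delta)\le m(K_\delta)$. Letting $\delta\to0$ gives $m(M_n\setminus M)\to0$ and $m(M)\le m(K)=m(M_n)$. It follows that $m(M_n\bigtriangleup M)\to0$.
\end{proof}

\section{The type of a sequence}

From now on, $\XX=\RR^d$ and $S_n=S_{u_n}$. We abbreviate $\sigma_n=\sigma_{u_n}$, $P_n=P_{u_n}$, and $\Pi_n=\Pi_{u_n}$, and denote the moment of inertia by $\I(f)=\int|x|^2f(x)\,dx$.

\begin{lem}[Linearization]\label{lem:linear}
Let $f\in\Cc$ be supported in $B_L$, and let $\phi\in C^2(\RR^d)$ satisfy $\|D^2\phi\|\le2C$ on $B_L$. Then, for every direction $u$,
$$
\Bigl|\int\phi\,(S_uf-P_uf)\,dx\Bigr|\le C\bigl(\I(f)-\I(S_uf)\bigr)\,.
$$
\end{lem}

\begin{proof}
Since $S_uf$ is invariant under $\sigma_u$, the integral equals $\int(P_u\phi)(S_uf-f)\,dx$. The functions $w_\pm=C|x|^2\pm P_u\phi$ are even and convex on each chord of $B_L$ parallel to $u$, and therefore increase with the distance from $u^\perp$. The Hardy-Littlewood inequality on these chords gives $\int w_\pm S_uf\le\int w_\pm f$, which is the claim.
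\end{proof}

The next lemma converts such estimates into a slow frame. The convergence to an orbit and the use of the nearest point projection follow~\cite{Ulivelli}. The additional point is that the increments are odd under $\sigma_n$, up to summable errors. This controls the spin of the frame.

\begin{lem}[Construction of a slow frame]\label{lem:frame}
Let $E$ be a finite-dimensional orthogonal representation of $O(d)$. Let $x_n\in E$ be defined for all large $n$, with
\begin{equation}\label{eq:almost}
\sigma_nx_n=x_n\,,\qquad\sum_n|x_n-P_nx_{n-1}|<\infty\,.
\end{equation}
Then $\{x_n\}$ approaches a single orbit $M$ of $O(d)$. For each $x\in M$ there is a slow frame $\{R_n\}$ such that $R_nx_n\to x$, and $\sigma_{R_nu_n}x=x$ for all large $n$.
\end{lem}

\begin{proof}
Put $e_n=x_n-P_nx_{n-1}$ and $w_n=x_{n-1}-P_nx_{n-1}$, so that
$$
x_{n-1}=x_n+w_n-e_n\,,\qquad\sigma_nw_n=-w_n\,.
$$
Since $P_n$ is an orthogonal projection, $|x_n|\le|x_{n-1}|+|e_n|$, and so $|x_n|$ converges. Moreover,
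$$
|w_n|^2=|x_{n-1}|^2-|x_n-e_n|^2\le|x_{n-1}|^2-|x_n|^2+2|x_n||e_n|\,.
$$
Therefore $\eta_n=|w_n|^2+|e_n|$ is summable.

The convex hull of any orbit is mapped into itself by each $P_n$. Hence, for $n\ge k$, the distance from $x_n$ to the convex hull of $O(d)x_k$ is at most $\sum_{i>k}|e_i|$. If $z,z'$ are accumulation points of $\{x_n\}$, it follows that $z'$ lies in the convex hull of $O(d)z$. Since $|z'|=|z|$ and the norm is strictly convex, $z'\in O(d)z$. This proves the first claim.

The orbit $M$ is a compact embedded submanifold of $E$, and the orbit map is a submersion onto $M$. By homogeneity, there is a constant $C$ with the following two properties. Every tangent vector $\xi$ at a point $z\in M$ equals $Az$ for some $A\in\mathfrak{so}(d)$ with $\|A\|\le C|\xi|$. Any two points $z,z'\in M$ are related by $z'=Uz$ for some $U\in O(d)$ with $\|U-I\|\le C|z-z'|$.

The nearest point projection $\pi$ onto $M$ is smooth near $M$ and commutes with $O(d)$. For large $n$, put $z_n=\pi(x_n)$. Then $\sigma_nz_n=z_n$, and by Taylor's formula,
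$$
z_{n-1}=z_n+\xi_n+O(\eta_n)\,,\qquad\xi_n=D\pi(x_n)w_n\,.
$$
The vector $\xi_n$ is tangent to $M$ at $z_n$. Since $\sigma_n$ fixes $x_n$, it commutes with $D\pi(x_n)$, and so $\sigma_n\xi_n=-\xi_n$. Write $\xi_n=Az_n$ with $\|A\|=O(|w_n|)$, and set $A_n=\frac12(A-\sigma_nA\sigma_n)$. Then
$$
A_nz_n=\xi_n\,,\qquad\Pi_nA_n\Pi_n=0\,,\qquad\|A_n\|^2=O(\eta_n)\,.
$$
The points $e^{A_n}z_n$ and $z_{n-1}$ of $M$ are at distance $O(\eta_n)$. Hence there is $U_n\in O(d)$ with $\|U_n-I\|=O(\eta_n)$ such that $Q_n=U_ne^{A_n}$ maps $z_n$ to $z_{n-1}$. Since $Q_n=I+A_n+O(\eta_n)$, Eq.~\eqref{eq:slow} holds.

Fix a large $n_0$, and choose $R_0=\dots=R_{n_0}$ with $R_{n_0}z_{n_0}=x$. For $n>n_0$, put $R_n=R_{n-1}Q_n$. Then $R_nz_n=x$ for all $n\ge n_0$. Consequently $R_nx_n\to x$, and $\sigma_{R_nu_n}x=R_n\sigma_nR_n^{-1}x=R_n\sigma_nz_n=x$.
\end{proof}

In the opposite direction, a slow frame protects symmetric functions from being rounded.

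\begin{lem}[Persistence]\label{lem:persist}
Suppose that $\Phi$ captures $\{u_n\}$ with the slow frame $\{R_n\}$. Then, for every $g\in\Sym(\Phi)$,
$$
\lim_{k\to\infty}\ \sup_{n\ge k}\|R_nT_{k,n}R_k^{-1}g-g\|_\infty=0\,.
$$
\end{lem}

\begin{proof}
By contraction, it suffices to treat a dense subset of $\Sym(\Phi)$. We take
$$
g=[\phi]^+\,,\qquad\phi=g_0*\zeta-c|x|^2\,,
$$
where $g_0\in\Sym(\Phi)$, $c>0$, and $\zeta$ is a smooth, radially decreasing mollifier of compact support. Convolutions of symmetric decreasing functions on $\RR$ are symmetric decreasing. Therefore, for $v\in\Phi$ and $y\perp v$, the function $t\mapsto\phi(y+tv)+ct^2$ is even and nonincreasing in $|t|$. Let $g$ be supported in $B_L$. All constants below depend only on $\phi$, $c$, and $L$.

Let $v\in\Phi$ and $\rho\in O(d)$, and put $\eps=\|\rho-I\|^2+\|\Pi_v(\rho-I)\Pi_v\|$. We claim that
\begin{equation}\label{eq:onestep}
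\|S_v(\rho g)-g\|_1\le C\eps\,.
\end{equation}
Split $N=\rho^{-1}-I$ into the parts $N_\pm=\frac12(N\pm\sigma_vN\sigma_v)$. Then $\|N_-\|\le\sqrt\eps$. Also $\|N_+\|\le\eps$, because
$$
N_+=\Pi_vN\Pi_v+\langle Nv,v\rangle\,v\otimes v\,,\qquad|\langle Nv,v\rangle|=\tfrac12|Nv|^2\,.
$$
By Taylor's formula,
\begin{equation}\label{eq:taylor}
\phi(\rho^{-1}x)\le\phi(x)+h(x)+C\eps\quad\text{on}\ B_L\,,
\end{equation}
where $h(x)=\langle\nabla\phi(x),N_-x\rangle$ is odd under $\sigma_v$.

Restrict $\phi$ and $h$ to a chord $\{y+tv\}\cap B_L$ with $y\perp v$, and regard them as functions of $t$. Then $\phi$ is even, $h$ is odd, $|\phi''|\le C$, and $|h'|\le C_1\sqrt\eps$. We show that for any two points $s\pm b$ of the chord, with $b\ge0$,
\begin{equation}\label{eq:twopoint}
\min_\pm\,(\phi+h)(s\pm b)\le\phi(b)+C\eps\,.
\end{equation}
Reversing the chord if necessary, we may assume that $s\ge0$. If $s\ge C_1\sqrt\eps/c$, then
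$$
(\phi+h)(s+b)\le\phi(b)-cs(s+b)+C_1\sqrt\eps\,(s+b)\le\phi(b)\,.
$$
If $s<C_1\sqrt\eps/c$, then the sum of the two values is
$$
\phi(b+s)+\phi(b-s)+h(b+s)-h(b-s)\le2\phi(b)+Cs^2+2C_1\sqrt\eps\,s\,,
$$
and the last two terms are $O(\eps)$. This proves Eq.~\eqref{eq:twopoint}.

Now suppose that $S_v(\rho g)(y+tv)>\lambda>0$. The part of the chord where $\phi\circ\rho^{-1}>\lambda$ has length greater than $2|t|$, so it contains two points $s\pm b$ with $b\ge|t|$. By Eqs.~\eqref{eq:taylor} and~\eqref{eq:twopoint}, $\lambda\le\phi(b)+C\eps\le\phi(t)+C\eps$. Thus $S_v(\rho g)\le g+C\eps$ everywhere. Since $S_v(\rho g)$ and $g$ are supported in $B_L$ and have the same integral, Eq.~\eqref{eq:onestep} follows.

Let $k$ be so large that $v_n=R_nu_n\in\Phi$ for $n>k$. The functions $g_n=R_nT_{k,n}R_k^{-1}g$ satisfy $g_k=g$ and
$$
g_n=S_{v_n}(\rho_ng_{n-1})\,,\qquad\rho_n=R_nR_{n-1}^{-1}=R_nQ_nR_n^{-1}\,.
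$$
The value $\eps_n$ of $\eps$ for the pair $(v_n,\rho_n)$ is the $n$-th term in Eq.~\eqref{eq:slow}. By contraction and Eq.~\eqref{eq:onestep}, $\|g_n-g\|_1\le\|g_{n-1}-g\|_1+C\eps_n$. Hence $\sup_{n\ge k}\|g_n-g\|_1\le C\sum_{n>k}\eps_n$, which tends to zero as $k\to\infty$. The Lipschitz constants of the $g_n$ are bounded by that of $g$, so the same is true in the uniform norm.
\end{proof}

We need one algebraic fact. Eaton and Perlman~\cite{EP} proved that the closure of a group generated by reflections, if it is infinite and acts irreducibly on a Euclidean space $V$, is all of $O(V)$.

\begin{lem}[Root sets]\label{lem:roots}
Let $\Phi$ be a root set.
\begin{itemize}
\item[(a)] There is an orthogonal decomposition $\RR^d=V_0\oplus\dots\oplus V_s$, with $s\ge0$, such that $\Phi$ is the union of a finite root system in $V_0$, possibly empty, and the unit spheres of $V_1,\dots,V_s$. Accordingly, $G_\Phi=W\times O(V_1)\times\dots\times O(V_s)$ with $W$ finite.
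\item[(b)] If $R\in O(d)$ fixes every function in $\Sym(\Phi)$, then $R\in G_\Phi$. If moreover $R=\sigma_v$, then $v\in\Phi$.
\end{itemize}
\end{lem}

\begin{proof}
Partition $\Phi$ into as many mutually orthogonal non-empty classes as possible. Each class is a root set in its span. Its reflections act irreducibly on that span, because each root either lies in a given invariant subspace or is orthogonal to it. By~\cite{EP}, an infinite class is the whole unit sphere of its span. Let $V_1,\dots,V_s$ be the spans of the infinite classes, and let $V_0$ be the orthogonal complement of their sum. This proves (a).

If $\psi$ is smooth, $G_\Phi$-invariant, and supported in $B_{1/2}$, then $1-|x|^2+\delta\psi$ is concave for small $\delta>0$, and its positive part belongs to $\Sym(\Phi)$. So the map $R$ in (b) fixes all such $\psi$. These functions separate the orbits near the origin, and therefore $Rx\in G_\Phi x$ for every $x$. In particular, $R$ preserves each $V_i$. The space $V_0$ is covered by the finitely many subspaces $\{x\in V_0:Rx=wx\}$ with $w\in W$, so it equals one of them. Thus $R\in G_\Phi$. If $R=\sigma_v$, then $v$ lies in some $V_i$. For $i\ge1$ this gives $v\in\Phi$ at once. For $i=0$, we use that every reflection in the group of a finite root system belongs to a root~\cite[Section 1.14]{Hum}.
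\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:type}]
Let $\{\tilde R_n\}$ be given by Theorem~\ref{thm:shape}, and let $\Lambda\subset\Cc$ be the set of all limits $\lim_n\tilde R_nT_{k,n}f$ with $k\ge0$ and $f\in\Cc$. Define
\begin{align*}
G&=\{R\in O(d):Rg=g\ \text{for all}\ g\in\Lambda\}\,,\\
\Phi&=\{v\in\SS^{d-1}:S_vg=g\ \text{for all}\ g\in\Lambda\}\,.
\end{align*}
The equation $S_vg=g$ says that $g(y+sv)\ge g(y+tv)$ whenever $y\perp v$ and $|s|\le|t|$. This is a closed condition on the pair $(v,g)$. Hence $\Phi$ is closed and contains the accumulation points of $\{\tilde R_nu_n\}$. The group $G$ preserves $\Phi$ and contains $\sigma_v$ for each $v\in\Phi$. So $\Phi$ is a root set, and $\Lambda\subset\Sym(\Phi)$.

\smallskip
{\em The frame.} A function in $\Cc$ is determined by its moments, and closed subgroups of $O(d)$ satisfy the descending chain condition. We can therefore find $g_1,\dots,g_p\in\Lambda$ and an integer $N$ such that $G$ is the stabilizer of the vector $x$ formed by the moments of $g_1,\dots,g_p$ up to order $N$. This vector lies in the representation $E$ that consists of $p$ copies of the dual of the polynomials of degree at most $N$, with an invariant inner product.

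Write $g_i=\lim_n\tilde R_nT_{k_i,n}f_i$, and let $x_n\in E$ be formed by the moments of the functions $T_{k_i,n}f_i$. Then $\tilde R_nx_n\to x$. Since the drops of $\I$ telescope, Lemma~\ref{lem:linear} shows that Eq.~\eqref{eq:almost} holds. Lemma~\ref{lem:frame} provides a slow frame such that $R_nx_n\to x$, and such that $v_n=R_nu_n$ satisfies $\sigma_{v_n}\in G$ for all large $n$.

Every accumulation point of $\{R_n\tilde R_n^{-1}\}$ fixes $x$, and so belongs to $G$. It follows that $R_nT_{k,n}f$ converges to the same limit as $\tilde R_nT_{k,n}f$, for all $k$ and all $f\in\Cc$. As noted in the proof of Theorem~\ref{thm:shape}, this implies (a).

\smallskip
{\em Capture.} By the closed condition above, $\dist(v_n,\Phi)\to0$. Choose $w_n\in\Phi$ with $|v_n-w_n|\to0$. Let $e^{A_n}$, with $A_n\to0$, be the rotation in the plane of these two vectors that takes $w_n$ to $v_n$ (with $A_n=0$ if they agree). Then $e^{2A_n}=\sigma_{v_n}\sigma_{w_n}\in G$ for large $n$. Since $G$ is a closed subgroup, $2A_n$ lies in its Lie algebra once it is small enough. Then $e^{A_n}\in G$, and $v_n\in G\Phi=\Phi$. Thus $\Phi$ captures $\{u_n\}$.

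\smallskip
{\em Density and minimality.} Suppose that $\Phi'$ captures $\{u_n\}$ with a slow frame $\{R'_n\}$, and let $Q$ be an accumulation point of $\{R_n(R_n')^{-1}\}$. Given $g\in\Sym(\Phi')$ and $\delta>0$, Lemma~\ref{lem:persist} provides $k$ and $f\in\Cc$ such that $\|R_n'T_{k,n}f-g\|_\infty\le\delta$ for all $n\ge k$. Apply $R_n(R'_n)^{-1}$ and pass to a subsequence to see that $\lim_nR_nT_{k,n}f$ lies within $\delta$ of $Qg$. Therefore
$$
\Sym(Q\Phi')\subset\overline\Lambda\subset\Sym(\Phi)\,,
$$
where the closure is taken in $\Cc$. For $\Phi'=\Phi$ and $R_n'=R_n$ we have $Q=I$, which proves (b). In general, each $\sigma_v$ with $v\in\Phi$ fixes all functions in $\Sym(Q\Phi')$. By Lemma~\ref{lem:roots}b, $\Phi\subset Q\Phi'$, which proves (c).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:criterion}]
If no proper root set captures the sequence, then $\Phi=\SS^{d-1}$. The limit of $R_nT_{k,n}f$ is then symmetric decreasing and equimeasurable with $f$, so it equals $f^*$. As $R_n^{-1}f^*=f^*$, the sequence is universal. Conversely, if the sequence is universal, then $\Sym(\Phi)$ consists of radial functions by Theorem~\ref{thm:type}b. Lemma~\ref{lem:roots}b gives $\Phi=\SS^{d-1}$, and by Theorem~\ref{thm:type}c no proper root set captures the sequence. By Lemma~\ref{lem:roots}a, every proper root set is contained in one of those listed. This proves (a).

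By Theorem~\ref{thm:type}b, all sequences $T_{k,n}f$ converge if and only if $R_n^{-1}g$ converges for each $g\in\Sym(\Phi)$. This means that $R'R^{-1}$ fixes $\Sym(\Phi)$ pointwise for any two accumulation points $R,R'$ of $\{R_n\}$. By Lemma~\ref{lem:roots}b, it is equivalent to $G_\Phi R=G_\Phi R'$.
\end{proof}

\section{Convergence of the perimeter}

For a bounded set $A$ of finite perimeter, the {\bf surface area measure} $\mu_A$ on $\SS^{d-1}$ is the image, under the outer normal, of the $(d\!-\!1)$-dimensional Hausdorff measure on the reduced boundary. Its total mass is $\Per(A)$. We refer to~\cite{Maggi}, in particular Chapters 13 and 20, for the standard facts used below.

Let $Z$ be a convex body with the origin in its interior, and let $h$ be its support function. If $K$ is compact, then
\begin{equation}\label{eq:minkowski}
\int h\,d\mu_K\le\liminf_{t\to0^+}\frac{m(K+tZ)-m(K)}{t}\,,
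\end{equation}
and $K$ has finite perimeter if the right hand side is finite. Indeed, let $\gamma(x)=\inf\{s\ge0:x\in K+sZ\}$. The Lipschitz functions $f_t=[1-\gamma/t]^+$ converge in $L_1$ to the indicator of $K$. They satisfy $h(-\nabla f_t)\le1/t$, and $\nabla f_t=0$ almost everywhere outside $(K+tZ)\setminus K$. So Eq.~\eqref{eq:minkowski} follows by lower semicontinuity. If $K$ is a smooth domain, the difference quotient converges to the left hand side.

\begin{lem}[Linearization of the surface area measure]\label{lem:surface}
For every $\phi\in C^2(\SS^{d-1})$ there is a constant $C$ such that
$$
\Bigl|\int\phi\,d(\mu_{S_uA}-P_u\mu_A)\Bigr|\le C\bigl(\Per(A)-\Per(S_uA)\bigr)
$$
for all directions $u$ and all bounded sets $A$ of finite perimeter.
\end{lem}

\begin{proof}
We recall the anisotropic form of Steiner's inequality: if $\sigma_uZ=Z$, then
\begin{equation}\label{eq:aniso}
\int h\,d\mu_{S_uA}\le\int h\,d\mu_A\,.
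\end{equation}
For a smooth compact domain $A$, this follows from Eq.~\eqref{eq:minkowski} and the classical inclusion $S_uA+tZ\subset S_u(A+tZ)$. In general, approximate $A$ in symmetric difference and in perimeter by smooth domains. The right hand side converges by Reshetnyak's continuity theorem, and the left hand side is lower semicontinuous.

Extend $\phi$ to be positively homogeneous of degree one. Choose $C$ so large that both functions $C|\xi|\pm\phi(\xi)$ are convex, and positive for $\xi\ne0$. For every $u$, the functions $C|\xi|\pm P_u\phi(\xi)$ are then support functions of bodies that are invariant under $\sigma_u$. Inserting them into Eq.~\eqref{eq:aniso} gives
$$
\Bigl|\int P_u\phi\,d(\mu_{S_uA}-\mu_A)\Bigr|\le C\bigl(\Per(A)-\Per(S_uA)\bigr)\,.
$$
This is the claim, since $\mu_{S_uA}$ is invariant under $\sigma_u$.
\end{proof}

The next lemma is due to Burchard and Chambers~\cite{BC} for compact sets and $N=d$. We adapt their argument.

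\begin{lem}[Regularization]\label{lem:BC}
Suppose that $u_1,\dots,u_N$ span $\RR^d$, and let $L>0$. There is a constant $C$ such that for every measurable $A\subset B_L$, the set $T_NA$ agrees up to a null set with a compact set of perimeter at most $C$.
\end{lem}

\begin{proof}
Put $Z_0=\{o\}$ and $Z_n=\Pi_nZ_{n-1}+[-u_n,u_n]$. The set $Z_n$ is convex and centrally symmetric, and has the same span as $u_1,\dots,u_n$. Thus $Z_N$ contains a centered ball. Let $K\subset B_L$ be compact, let $K_n=T_nK$, and let $0<t\le1$. Since $S_u(K+z)=S_uK+\Pi_uz$, monotonicity gives
$$
K_n+tZ_n\subset S_{u_n}(K_{n-1}+tZ_{n-1})+t[-u_n,u_n]\,.
$$
Adding the segment lengthens each chord by $2t$, and the chords lie over a bounded subset of $u_n^\perp$. So each step adds at most $Ct$ to the volume. It follows that $m((K_N)_\delta)\le m(K)+C\delta$ for $0<\delta\le\delta_0$, with $C$ and $\delta_0$ independent of $K$.

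Exhaust $A$, up to a null set, by increasing compact subsets $K^j$. The union of the increasing sets $T_NK^j$ agrees with $T_NA$ up to a null set. Its closure $K'$ satisfies $K'_\delta\subset\bigcup_j(T_NK^j)_{2\delta}$, and so $m(K'_\delta)\le m(A)+2C\delta$ for small $\delta$. Hence $m(K')=m(A)$, and $K'$ agrees with $T_NA$ up to a null set. By Eq.~\eqref{eq:minkowski}, $\Per(K')\le2C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:per}]
A universal sequence spans $\RR^d$, since otherwise it would fix some non-trivial translates of symmetric decreasing functions. Choose $N$ as in Lemma~\ref{lem:BC}. We may assume that $m(A)>0$. Let $K$ be the compact representative of $T_NA$, and put $K_n=T_{N,n}K$ and $\mu_n=\mu_{K_n}$ for $n\ge N$. The perimeters of the $K_n$ decrease to a finite limit $p$. Since $K_n\to A^*$ in symmetric difference, $p\ge\Per(A^*)$ by lower semicontinuity.

Let $\omega$ be the uniform probability measure on $\SS^{d-1}$. We claim that
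\begin{equation}\label{eq:isotropic}
\mu_n\to p\,\omega\quad\text{weakly}\,.
\end{equation}
Fix a degree, and let $x_n$ be the functional defined by $\mu_n$ on the polynomials on $\SS^{d-1}$ of at most that degree. By Lemma~\ref{lem:surface}, the $x_n$ satisfy Eq.~\eqref{eq:almost}. Let $x$ and $\{R_n\}$ be as in Lemma~\ref{lem:frame}. Then $\{v:\sigma_vx=x\}$ is a root set that captures $\{u_n\}$. By Corollary~\ref{cor:criterion}a, it is the whole sphere. So $x$ is invariant under $O(d)$, and $x_n\to x$. An invariant functional is a multiple of the spherical mean, and testing with the constant function shows that the multiple is $p$. Since the degree was arbitrary, Eq.~\eqref{eq:isotropic} follows.

Let $r_n=\max\{|y|:y\in K_n\}$, and let $r$ be the radius of $A^*$. The set $T_{N,n}(K_\delta)$ converges to $(K_\delta)^*$ in symmetric difference. By Eq.~\eqref{eq:smoothing}, it contains the ball of radius $\delta$ about each point of $K_n$. Hence $\limsup r_n$ is at most the radius of $(K_\delta)^*$. Letting $\delta\to0$, we obtain $\limsup r_n\le r$.

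Let $\kappa_j$ be the volume of the unit ball in $\RR^j$. The integral $\int|\langle\nu,u_n\rangle|\,d\mu_n(\nu)$ is the total variation of the indicator of $K_n$ in the direction $u_n$. Each line in that direction meets $K_n$ in at most one segment, and so
$$
\int|\langle\nu,u_n\rangle|\,d\mu_n(\nu)\le2\kappa_{d-1}r_n^{d-1}\,.
$$
The functions $|\langle\cdot,u\rangle|$ with $u\in\SS^{d-1}$ form a compact family in the uniform norm, and each has mean $2\kappa_{d-1}/(d\kappa_d)$. By Eq.~\eqref{eq:isotropic}, the left hand side converges to $2p\kappa_{d-1}/(d\kappa_d)$. We conclude that $p\le d\kappa_dr^{d-1}=\Per(A^*)$.

For a function $f$, the coarea formula expresses the total variation of $T_nf$ as
$$
\int_0^{\|f\|_\infty}\Per(T_n\{f>t\})\,dt\,.
$$
By Lemma~\ref{lem:BC}, the integrand is uniformly bounded for $n\ge N$. The second claim follows by dominated convergence.
\end{proof}

\section{Examples}\label{sec:examples}

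We first derive Eq.~\eqref{eq:plane}. A proper root set in the plane consists of $2q$ equally spaced vectors, for some $q\ge1$. The increments of a slow frame are eventually rotations, by angles $\theta_n\in(-\pi,\pi]$. Since $\|\Pi_n(Q_n-I)\Pi_n\|=1-\cos\theta_n$, Eq.~\eqref{eq:slow} reduces to $\sum\theta_n^2<\infty$. Thus the root set captures the sequence exactly when $\beta_n-\beta_{n-1}+\theta_n$ is eventually a multiple of $\pi/q$, for some square-summable $\{\theta_n\}$. This is the case if and only if the $q$-th series in Eq.~\eqref{eq:plane} converges.

In any dimension, a slow frame is nearly constant on blocks of indices that are not too long. Both parts of Corollary~\ref{cor:examples} come from this observation.

\begin{lem}[Recurrent blocks]\label{lem:blocks}
Let $F\subset\SS^{d-1}$. Suppose that for every finite $F'\subset F$ and every $\eps>0$ there is an integer $\ell$ such that, for infinitely many $n$, each point of $F'$ lies within $\eps$ of $\{u_{n+1},\dots,u_{n+\ell}\}$. Then every root set that captures $\{u_n\}$ contains a congruent copy of $F$. In particular, the sequence is universal if $F$ is generating.
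\end{lem}

\begin{proof}
Let $\Phi$ capture the sequence with the slow frame $\{R_n\}$. For fixed $\ell$ we have $\max_{1\le i\le\ell}\|R_{n+i}-R_n\|\to0$. Hence the compact set
$$
\{R\in O(d):\dist(Rw,\Phi)\le2\eps\ \text{for all}\ w\in F'\}
$$
contains some $R_n$. As $F'$ and $\eps$ vary, these sets have the finite intersection property, and a common point $R$ satisfies $RF\subset\Phi$.
\end{proof}

For instance, let $\{w_i\}$ be dense in a given root set $\Phi$. The sequence
$$
w_1;\ w_1,w_2;\ w_1,w_2,w_3;\ \dots
$$
is captured by $\Phi$ with a constant frame, and by the lemma its type is $\Phi$.

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
For (a), suppose that a proper root set $\Phi$ captures the sequence with the slow frame $\{R_n\}$. Choose a cap $\Gamma$ with $\omega(\Gamma)>0$ at positive distance from $\Phi$. Fix $\lambda\ge1$, and put
$$
\ell=\lceil\lambda\sqrt N\,\rceil\,,\qquad\tau_N=\sum_{i>N}\|Q_i-I\|^2\,.
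$$
The interval $(N,2N]$ contains $\lfloor N/\ell\rfloor$ disjoint blocks of $\ell$ consecutive integers. One of them, say $(n,n+\ell]$, contributes at most $\tau_N/\lfloor N/\ell\rfloor$ to the sum. By the Cauchy-Schwarz inequality,
$$
\max_{n<i\le n+\ell}\|R_i-R_n\|^2\le\frac{\ell\,\tau_N}{\lfloor N/\ell\rfloor}\longrightarrow0\qquad(N\to\infty)\,.
$$
For large $N$, none of the directions in this block lies in the cap $R_n^{-1}\Gamma$. Therefore
$$
\lambda\sqrt N\,\omega(\Gamma)\le nD(n)+(n+\ell)D(n+\ell)\le C\sqrt N\,,
$$
with $C$ independent of $\lambda$. This is impossible for large $\lambda$.

For (b), first let the $U_n$ be pairwise independent, and let $F$ be a countable dense subset of the support of their distribution. Fix a finite $F'\subset F$ and $\eps>0$, and put $p_w=P(|U_1-w|<\eps)>0$ for $w\in F'$. By Chebyshev's inequality, a given block of $\ell$ directions misses the $\eps$-neighborhood of $w$ with probability at most $1/(\ell p_w)$. So each block meets all these neighborhoods with probability at least $1-\sum_w1/(\ell p_w)$. By Fatou's lemma, infinitely many blocks do so with at least the same probability. Letting $\ell\to\infty$, we find that almost surely some $\ell$ has the property required in Lemma~\ref{lem:blocks}. It remains to intersect over all $F'$ and all rational $\eps$.

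In the stationary case, Poincar\'e's recurrence theorem for the shift shows that, almost surely, every initial block $(U_1,\dots,U_\ell)$ is an accumulation point of the later blocks of length $\ell$. Apply Lemma~\ref{lem:blocks} with $F=\{U_1,U_2,\dots\}$.
\end{proof}

We end with two examples which show that the hypotheses cannot be relaxed. The first is a slowly turning sequence of the kind considered in~\cite{BBGV}. In the plane, let $\beta_n=n^\tau$ with $0<\tau<1/2$. The increments are square-summable, so the sequence is not universal. During the $j$-th turn around the circle, the number of visits to an arc differs from its proportional share by $O(j^{1/\tau-2})$. Up to time $N$ there are $O(N^\tau)$ complete turns, and the last, incomplete turn has $O(N^{1-\tau})$ terms. Thus $D(N)=O(N^{-\tau})$, and the exponent in Corollary~\ref{cor:examples}a is sharp for $d=2$.

The second example explains the spin term in Eq.~\eqref{eq:slow}. Take a universal sequence $\{w_j\}$ in $\SS^2$, and repeat the $j$-th direction $2^j+1$ times. Since $S_wS_w=S_w$, the new sequence $\{u_n\}$ is still universal. While $w_j$ is being repeated, turn a great circle through $w_j$ about the axis $w_j$, in $2^j$ equal steps, until it also contains $w_{j+1}$. This defines a frame with $\sum\|Q_n-I\|^2<\infty$ that moves all the $u_n$ into one great circle, which is a proper root set. Without the second term in Eq.~\eqref{eq:slow}, Corollary~\ref{cor:criterion}a would therefore fail.

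\end{document}
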